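# Weak Euler flows beyond $H^{1/2}$ that do not conserve helicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct weak solutions of the three-dimensional incompressible Euler equations that are continuous in time with values in $H^s$, for some $s>1/2$, and whose energy and helicity are prescribed functions of time. This answers the question of Buckmaster and Vicol on the conservation of helicity in $C_tH^{1/2}$. It also shows that $1/2$ is not the Sobolev threshold for uniqueness or for energy conservation. The proof combines thin swirling sheets, which reduce the $L^1$ norm of the error force, with a convex integration scheme whose frequency varies from point to point.

## 1. Introduction

Consider the Euler equations
$$\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0$$
on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ or $\mathbb R^3$. A *weak solution* is a divergence-free $u\in C_tL^2$ that satisfies the first equation against divergence-free test fields. Smooth solutions conserve the energy and the helicity,
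$$\mathcal E(u)=\tfrac12\int|u|^2,\qquad \mathcal H(u)=\langle\operatorname{curl}u,u\rangle_{H^{-1/2},H^{1/2}}.$$
The helicity is a continuous quadratic form on $H^s$ exactly when $s\ge1/2$.

### Previous results

Cheskidov, Constantin, Friedlander and Shvydkoy [7] proved that helicity is conserved in $L^\infty_tH^{1/2}\cap L^3_tB^{2/3}_{3,c(\mathbb N)}$, and that energy is conserved in $L^3_tH^s$ for $s>5/6$. Inversi and Sorella [14] and Boutros and Titi [2] derived local helicity balances with a defect term. The authors of [14] point out that they know of no solution that fails to conserve helicity.

Buckmaster and Vicol asked for such a solution in $C_tH^{1/2}$ ([6, Conjecture 2.7]; see [13, §1.1]). They also asked whether solutions that do not conserve energy exist in $H^s$ for every $s<5/6$ [5, Problem 5].

The method of De Lellis and Székelyhidi [10] led to Isett's non-conservative solutions in $C^{1/3-}$ [15]. On the $L^2$ scale, the best known regularity is $C_tH^s$ for every $s<1/2$. It is due to Buckmaster, Masmoudi, Novack and Vicol [3], with refinements in [18, 12]. The exponent $1/2$ is described in [3] as a key obstruction to the method. Cheskidov and Luo [8] obtain solutions in $L^1_tC^{1-}$, but without bounded energy.

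The strongest previous result on helicity is that of Giri, Kwon and Novack [13]. They define a *generalized* helicity for certain fields rougher than $H^{1/2}$. They prescribe it, together with the energy, for solutions in $C_tH^s$ with $s<1/2$.

### New results

**Theorem 1.** *There is $s>1/2$ with the following property. Let $B$ be a ball in $\mathbb T^3$ or $\mathbb R^3$, and let $T>0$.*

*(a) For all Lipschitz functions $e:[0,T]\to(0,\infty)$ and $h:[0,T]\to\mathbb R$, there is a weak solution $u\in C([0,T];H^s)$, supported in $B$, such that*
$$\mathcal E(u(t))=e(t),\qquad \mathcal H(u(t))=h(t)\qquad\text{for all }t\in[0,T].$$

*(b) Every continuous function on $[0,T]$ is the helicity of a weak solution in $C([0,T];H^{1/2})$ supported in $B$.*

Thus helicity can vary while the energy stays constant. In $C_tH^{1/2}$, continuity is the only restriction on the helicity.

**Theorem 2.** *There is $s>1/2$ such that, for every $T>0$ and any two smooth divergence-free fields $u_0,u_1$ on $\mathbb T^3$ with the same mean, there is a weak solution $u\in C([0,T];H^s)$ with $u(0)=u_0$ and $u(T)=u_1$.*

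The gain $s-1/2$ is small, and we do not compute it. We do not reach the exponents $2/3$ and $5/6$ above. We also make no claim about bounded solutions, to which the local balance of [14] applies.

### Idea of the proof

Heuristically, a Reynolds stress $R$ of size $\delta$ and frequency $\lambda$ is cancelled by a velocity whose squared $H^{1/2}$ norm is at least of order $\int\lambda\delta$. This is the $L^1$ size of the force $\operatorname{div}R$. Pipe flows move that force to smaller scales without reducing it, which explains the barrier at $1/2$. We use two different steps.

The *sheet step* makes the force small in $L^1$. We almost fill space with narrow parallel cylinders and put a fast swirl in a very thin layer near the wall of each. The swirl sustains a pressure jump across the layer. The pressure inside can then vary along the axis, and its gradient cancels the force in the bulk. This is a dynamical analogue of Alberti's Lusin theorem for gradients [1]. The price is a polynomially large velocity gradient.

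The *pipe step* restores the balance between the velocity gradient and the stress, and loses only a logarithm in $\int\lambda\delta$. It uses Mikado flows [9] in concentrated form [4, 17], and the pipe dodging of [3, 18]. Pointwise majorants for the stress appear in [12]. Here the *frequency* is also a function of the point: near a pipe it is the inverse distance to that pipe. This removes the need for the higher-order stresses of [3, 18].

One sheet step followed by a fixed number of pipe steps halves $\int\lambda\delta$ and multiplies $\lambda$ by a bounded factor. This gives an exponent above $1/2$.

## 2. Preliminaries

Fix $K=30$. In Sections 2, 4 and 5, implicit constants are absolute, apart from a dependence on the order of differentiation. The norms $C^n$ are taken in space-time. Lebesgue and Sobolev norms are taken in space at a fixed time. Write
$$D_v=\partial_t+v\cdot\nabla,\qquad \mathcal L_vw=\partial_tw+\operatorname{div}(v\otimes w+w\otimes v),\qquad Q_a=\{|x|<a,\ |t|<a\}.$$

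### States and gauges

A *state* is a pair $(u,R)$ of smooth compactly supported fields on $\mathbb T^3\times\mathbb R$, with $u$ divergence-free and $R$ a symmetric tensor. Two states are *equivalent* if their values of $\partial_tu+\operatorname{div}(u\otimes u-R)$ differ by a gradient. So $(u+w,R')$ is equivalent to $(u,R)$ when
$$\mathcal L_uw+\operatorname{div}(w\otimes w+R-R')\quad\text{is a gradient}.\tag{2.1}$$

For $\lambda,S>0$, define the pointwise quantity
$$[f]_{v,\lambda,S}=\max\ \lambda^{-n_1}S^{-n_2}|Z_1\cdots Z_nf|.$$
The maximum is over words of length $0\le n\le K$ with $n_1$ letters in $\{\partial_1,\partial_2,\partial_3\}$ and $n_2$ letters $D_v$. The weights are not differentiated, and $[f]$ decreases when they increase. The Leibniz rule gives $[fg]\lesssim[f][g]$. It also gives, at each point,
$$[V]_{v,\lambda,S}\lesssim S/\lambda\quad\Longrightarrow\quad [f]_{v+V,\lambda,S}\lesssim[f]_{v,\lambda,S}.\tag{2.2}$$

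**Definition.** Let $M\ge1$. An *$M$-gauge* for $(u,R)$ is a pair of bounded Lipschitz functions $(\lambda,\delta)$ on $\mathbb T^3\times\mathbb R$, with $\lambda\ge1$ and $\inf\delta>0$, such that, with $S=M\lambda\delta^{1/2}$,
$$|\nabla\log g|\le\lambda,\qquad |D_u\log g|\le S\qquad\text{a.e., for }g=\lambda\text{ and }g=\delta,\tag{G1}$$
$$[\nabla u]_{u,\lambda,S}\le S,\qquad [R]_{u,\lambda,S}\le\delta.\tag{G2}$$

An $M$-gauge is also an $M'$-gauge for every $M'\ge M$. If (G1) and (G2) hold with a factor $C\ge1$ on the right, then $(C\lambda,C\delta)$ is an $M$-gauge.

### Cells

Given a point $P=(x_P,t_P)$, let $X_P$ be the trajectory of $u$ through $P$. Let $\lambda_P,\delta_P,S_P$ be the values at $P$. For a small constant $c$, the *cell coordinates* $(x',t')$ and the rescaled velocity are defined by
$$x=X_P(t)+\frac{c\,x'}{\lambda_P},\qquad t=t_P+\frac{c\,t'}{S_P},\qquad v_P=\frac{\lambda_P}{S_P}(u-\dot X_P).$$
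The *cell* of $P$ is the set $Q_{10}$ in these coordinates. We drop the primes when working in a cell. Note that $D_u=(S_P/c)D_{v_P}$.

Measure $w$ in units of $\delta_P^{1/2}$ and stresses in units of $\delta_P$. Then the expression in (2.1) becomes a constant multiple of
$$M\mathcal L_{v_P}w+\operatorname{div}(w\otimes w+R-R').\tag{2.3}$$

**Lemma 3.** *There is an absolute $L\ge10$ such that the following holds for each sufficiently small fixed $c$. Every state with a gauge has a finite set $\mathcal P\subset\operatorname{supp}R$ whose cells have these properties.*

1. *The cell of $P$ meets $O(1)$ other cells, all contained in its $Q_L$. The corresponding coordinate changes are bounded in $C^{K+1}$.*
2. *On $Q_{2L}$, the functions $\lambda,\delta,S$ are within a factor $2$ of their values at $P$. Moreover $v_P(0,t)=0$, $|\nabla v_P|\le2c$, and $\|v_P\|_{C^K}+\|\nabla v_P\|_{C^K}\lesssim1$ there.*
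3. *We have $R=\sum_P\delta_PR_P$, where $R_P=\chi_PR/\delta_P$, $\chi_P\in C_c^\infty(Q_2)$, and $\|\chi_P\|_{C^K}+\|R_P\|_{C^K}\lesssim1$.*

*Proof.* Put $\mathcal Q_P(a)=\{|t-t_P|<a/S_P,\ |x-X_P(t)|<a/\lambda_P\}$. By (G1), $|D_u(1/S)|\le3/2$ and $|\nabla(1/\lambda)|\le1$. Integrate (G1) first along $X_P$ and then in space. This shows that $\lambda,\delta,S$ are within a factor $2$ of their central values on $\mathcal Q_P(c_0)$, for an absolute $c_0>0$.

On that set $|\nabla u|\le2S_P$. Gronwall's inequality for two central trajectories therefore gives an absolute $C_0$ such that, for $a\le c_0/C_0$,
$$\mathcal Q_P(a)\cap\mathcal Q_{P'}(a)\ne\emptyset\quad\Longrightarrow\quad\mathcal Q_{P'}(a)\subset\mathcal Q_P(C_0a).$$
Let $L=10C_0$ and $2Lc\le c_0$. Choose a maximal set $\mathcal P\subset\operatorname{supp}R$ for which the sets $\mathcal Q_P(c/C_0)$ are disjoint. It is finite, and the sets $\mathcal Q_P(c)$ cover $\operatorname{supp}R$. Comparing volumes bounds the number of cells that meet a given one.

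In cell coordinates, (G2) bounds all words of length at most $K$ applied to $\nabla v_P$ and to $R/\delta_P$. Since $v_P(0,t)=0$, we have $\|v_P\|_{C^n}\lesssim\|\nabla v_P\|_{C^n}$. Substituting $\partial_t=D_{v_P}-v_P\cdot\nabla$ and inducting on $n$ gives the $C^K$ bounds.

A coordinate change consists of bounded dilations, a time shift, and a translation along a trajectory of $v_P$. It is therefore bounded in $C^{K+1}$. Finally, let $\varphi_P$ be a fixed cutoff in cell coordinates, equal to $1$ on $Q_1$ and supported in $Q_2$. Order $\mathcal P$ and put $\chi_P=\varphi_P\prod_{P'<P}(1-\varphi_{P'})$. ∎

Let $\Xi$ consist of the six vectors $(e_i\pm e_j)/\sqrt2$ with $i<j$. The matrices $\xi\otimes\xi$ form a basis of the symmetric matrices, and their sum is $2I$. Hence there are linear functionals $\gamma_\xi$ with
$$G=\sum_{\xi\in\Xi}\gamma_\xi(G)\,\xi\otimes\xi,\qquad\gamma_\xi(G)\ge\tfrac14\quad\text{for $G$ near $I$}.\tag{2.4}$$

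We fix $c$ once and for all, so small that the flow of $v_P$ on $Q_L$ is close to the identity in $C^1_x$. How close is dictated by (2.4) and by the inclusions between the cylinders $Q_a$ used below. The constant $c$ does not depend on $M$.

### Inverse divergences

We use Bogovskii's operator $\mathcal B$ on a ball in $\mathbb R^2$ or $\mathbb R^3$ [11, §III.3]. It is linear and maps $C_c^\infty$ functions of mean zero to $C_c^\infty$ vector fields. It satisfies $\operatorname{div}\mathcal Bf=f$ and $\|\mathcal Bf\|_{W^{n+1,p}}\le C_{n,p}\|f\|_{W^{n,p}}$ for $n\ge0$ and $1<p<\infty$.

Below, $*$ denotes a bilinear expression with constant coefficients. An operator as in part (c) also appears in [16].

**Lemma 4.** *All fields in this lemma are smooth, and $A,\Theta,f$ have compact support in space.*

*(a) Put $\mathcal SA=2(\operatorname{div}A)I-\nabla A-\nabla A^T$, so that $\operatorname{curl}\operatorname{curl}A=\operatorname{div}\mathcal SA$. If $\operatorname{div}v=0$, then $\mathcal L_v(\operatorname{curl}\operatorname{curl}A)$ is the divergence of a symmetric tensor of the form*
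$$\mathcal SD_vA+\nabla v*\nabla A+\nabla^2v*A.$$

*(b) Let $x=\Phi(y,z)$, with $(y,z)\in\mathbb R^2\times\mathbb R$, be volume-preserving coordinates, and let $\mathbf e=\partial_z\Phi$. Then*
$$\operatorname{div}\big((\partial_{y_k}\partial_{y_l}\Theta^{kl})\,\mathbf e\otimes\mathbf e\big)=\operatorname{div}\Sigma,$$
*where $\Sigma$ is symmetric and is a linear combination of $\partial_z\nabla_y\Theta$, $\nabla_y\Theta$, $\partial_z^2\Theta$, $\partial_z\Theta$ and $\Theta$. The coefficients are polynomials in the derivatives of $\Phi$ of orders $1$ to $3$.*

*(c) On a fixed ball there is a linear operator $\mathcal R$, defined on fields with $\int f=0$ and $\int x\times f=0$, such that $\mathcal Rf$ is symmetric, smooth and compactly supported in the ball. It satisfies $\operatorname{div}\mathcal Rf=f$ and $\|\mathcal Rf\|_{W^{n+1,p}}\le C_{n,p}\|f\|_{W^{n,p}}$ for $1<p<\infty$.*

*Proof.* Let $\phi(x)$ be a test field and $E=\frac12(\nabla\phi+\nabla\phi^T)$. A field is the divergence of a symmetric tensor $\Sigma$ if its pairing with every $\phi$ is $-\int\Sigma:E$.

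(a) Write $\mathcal C=\operatorname{curl}\operatorname{curl}$. The pairing is $\int\partial_tA\cdot\mathcal C\phi-\int A\cdot\mathcal C(2Ev)$. Since $2Ee_k=\partial_k\phi+\nabla\phi_k$, we have
$$\mathcal C(2Ev)=v\cdot\nabla\mathcal C\phi+\nabla v*\nabla E+\nabla^2v*E.$$
Integration by parts gives the claim.

(b) The Saint-Venant identity is
$$\partial_a\partial_bE_{cd}+\partial_c\partial_dE_{ab}=\partial_a\partial_cE_{bd}+\partial_b\partial_dE_{ac}.$$
It holds in any coordinates if the derivatives are covariant. For the components of $E$ in the coordinates $(y,z)$, it gives
$$\partial_{y_k}\partial_{y_l}E_{zz}=\partial_z\partial_{y_k}E_{lz}+\partial_z\partial_{y_l}E_{kz}-\partial_z^2E_{kl}+\cdots.$$
The omitted terms have order at most one in $E$, and their coefficients are formed from the Christoffel symbols. Only the terms of order zero contain derivatives of those symbols. Since $\mathbf e\otimes\mathbf e:E=E_{zz}$, it remains to multiply by $\Theta^{kl}$ and integrate by parts.

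(c) Let $G^{ik}=(\mathcal Bf^i)^k$. Its antisymmetric part has mean zero because $\int x\times f=0$. Using $\mathcal B$ again, write that part as $\partial_lY^{ikl}$ with $Y^{ikl}=-Y^{kil}$. Then take
$$(\mathcal Rf)^{ik}=\tfrac12(G^{ik}+G^{ki})+\partial_l(Y^{ilk}+Y^{kli}).\qquad∎$$

## 3. The iteration

A *step of size $\Gamma$* passes from a state $(u,R)$ with gauge $(\lambda,\delta)$ to an equivalent state $(u+w,R')$ with gauge $(\lambda',\delta')$. We require that $w$ and $R'$ be supported in the cells of Lemma 3, and that
$$2\lambda\le\lambda'\le\Gamma\lambda,\qquad S'\ge2S,\qquad |w|+\lambda^{-1}|\nabla w|\le\Gamma\delta^{1/2}.\tag{3.1}$$
The parameter $M$ may change in a step, and $S'$ is formed with its new value.

The next two propositions hold with absolute constants $M_0,C,N$. They are proved in Sections 4 and 5.

**Proposition A (pipes).** *Let $M\ge M_0$. A state with an $M$-gauge admits a step of size $M^3$ to a state with an $M^{14/15}$-gauge such that, at every time,*
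$$\int\lambda'\delta'\,dx\le C\log M\int\big(\lambda|R|+|\nabla R|+M^{-1/15}\lambda\delta\big)\,dx.$$

**Proposition B (sheets).** *Let $M\ge M_0$. A state with an $M$-gauge admits a step of size $M^N$ to a state with the $M^N$-gauge $(2\lambda,M^N\delta)$ such that, at every time,*
$$\int\big(\lambda|R'|+|\nabla R'|\big)\,dx\le M^{-1}\int\lambda\delta\,dx.$$

**Theorem 5.** *There are absolute constants $s_0>1/2$, $M$ and $C$ with the following property. Let $(v,R)$ be a state with a constant $M$-gauge $(\lambda_0,\delta_0)$, and put $S_0=M\lambda_0\delta_0^{1/2}$. Then there is a divergence-free $u\in C(\mathbb R;H^{s_0}(\mathbb T^3))$ such that:*

1. *$\partial_tu+\operatorname{div}(u\otimes u)$ and $\partial_tv+\operatorname{div}(v\otimes v-R)$ agree on divergence-free test fields;*
2. *$\sup_t\|u-v\|_{H^{1/2}}^2\le C\lambda_0\delta_0$;*
3. *$u-v$ is supported within space-time distance $C\big(\lambda_0^{-1}+(1+\|v\|_{C^0})S_0^{-1}\big)$ of $\operatorname{supp}R$.*

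*Proof.* **One cycle.** Start from any state with an $M$-gauge $(\lambda,\delta)$ and apply Proposition B. Regard the resulting gauge as an $M_1$-gauge, where $M_1=M^{15(N+1)}$. Then apply Proposition A $k$ times, where $k$ is the least integer with $15(N+1)(14/15)^k\le1$.

Each application has parameter between $M$ and $M_1$, and the final gauge $(\lambda_*,\delta_*)$ is an $M$-gauge. The number $k$ does not depend on $M$.

In the first application of Proposition A, the integral on the right is at most $4M^{-1}\int\lambda\delta$, because $M_1^{-1/15}M^N=M^{-1}$. In each later application, (G2) bounds the integrand by an absolute multiple of the current $\lambda\delta$. Hence, with an absolute constant $C'$,
$$\int\lambda_*\delta_*\le\frac{(C'\log M)^k}{M}\int\lambda\delta\le\frac12\int\lambda\delta$$
once $M$ is large. Fix such an $M$. All steps of a cycle now have size at most a fixed $\Gamma$. For the rest of the proof, implicit constants may depend on $M$.

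**Convergence.** Repeat the cycle, starting from $(v,R)$. Every gauge in the $n$-th cycle satisfies
$$\lambda\le\Gamma^{(k+1)n}\lambda_0,\qquad\sup_t\int\lambda\delta\lesssim2^{-n}\lambda_0\delta_0.\tag{3.2}$$

For $1/2\le s\le3/4$, the perturbation in any step satisfies
$$\|w\|_{H^s}^2\lesssim\int\lambda^{2s}\delta.\tag{3.3}$$
To see this, consider $\iint|w(x)-w(y)|^2|x-y|^{-3-2s}\,dx\,dy$. Where $|x-y|\le c_0/\lambda(x)$, use the gradient bound in (3.1) and the local comparability of $\lambda$ and $\delta$. Do the same where $|x-y|\le c_0/\lambda(y)$. On the remaining set use $|w(x)-w(y)|^2\lesssim\delta(x)+\delta(y)$. Each part is bounded by the right side of (3.3), and so is $\|w\|_{L^2}^2$.

Choose $s_0\in(1/2,3/4]$ with $\Gamma^{(k+1)(2s_0-1)}\le3/2$. By (3.2) and (3.3), the perturbations are absolutely summable in $C_tH^{s_0}$, and property 2 holds for the limit $u$. The stresses tend to zero in $C_tL^1$, because $|R|\le\delta\le\lambda\delta$. This gives property 1.

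**Support.** Before a given step, let $Z$ be the union of the supports of all stresses and perturbations so far. The centre $P$ of each cell lies in $Z$. Outside $Z$ the current velocity is $v$, so $X_P$ has speed at most $\|v\|_{C^0}$ there. The cell therefore lies within distance $O\big(\lambda_P^{-1}+(1+\|v\|_{C^0})S_P^{-1}\big)$ of $Z$. Both $\lambda$ and $S$ at least double in each step, and summing gives property 3. ∎

## 4. Proof of Proposition A

Set
$$\varepsilon=M^{-1/15},\qquad \ell=\varepsilon^8,\qquad r=\varepsilon^{26},\qquad \mu=\varepsilon+\delta^{-1}\big(|R|+\lambda^{-1}|\nabla R|\big).$$
In cell coordinates, the pipes will have spacing $\ell$ and radius $r$.

We have $\varepsilon\le\mu\lesssim1$, and $\mu$ has Lipschitz constant $O(1)$ in cell coordinates. Its values are therefore comparable on sets of diameter $O(\ell)$. By Lemma 3, $|R_P|+|\nabla R_P|\lesssim\mu$.

### Step 1. Amplitudes

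Work in the cell of $P$ and write $v=v_P$. Mollify $v$ and $R_P$ in space-time at scale $\varepsilon$, using a compactly supported kernel whose moments of orders $1,\dots,K$ vanish. The results $\bar v$ and $\bar R$ satisfy $\operatorname{div}\bar v=0$ and
$$\|v-\bar v\|_{C^n}+\|R_P-\bar R\|_{C^n}\lesssim\varepsilon^{K-n}\qquad(0\le n\le K).\tag{4.1}$$

Let $\Phi$ be the flow of $\bar v$ from time $0$, and let $F=\nabla\Phi$. The flow gives volume-preserving Lagrangian coordinates on $Q_8$, and $F$ is close to $I$. We identify functions with their expressions in these coordinates.

Call $f$ *slow* if $\|f\|_{C^n}\lesssim\varepsilon^{-n}$ for every $n\ge0$. The fields $\bar v,\bar R,\Phi$ and their derivatives up to order four are slow. For $\Phi$ this follows from the standard estimate $\|\Phi\|_{C^n}\lesssim1+\|\bar v\|_{C^n}$.

Fix $\zeta\in C_c^\infty(Q_4)$ equal to $1$ on $Q_3$. With a large absolute constant $C_1$, put
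$$\rho=C_1(\varepsilon^2+|\bar R|^2)^{1/2},\qquad b_\xi=\zeta\,\gamma_\xi\big(F^{-1}(\rho I-\bar R)F^{-T}\big)^{1/2}.$$
By (2.4), $b_\xi$ is smooth and
$$\bar R+\sum_\xi b_\xi^2\,F\xi\otimes F\xi=\zeta^2\rho I.\tag{4.2}$$
As a function of $(\varepsilon,\bar R)\neq0$, the amplitude $b_\xi$ is smooth and homogeneous of degree $1/2$. The chain rule therefore gives
$$b_\xi\text{ and }\nabla(b_\xi^2)\text{ are slow},\qquad b_\xi^2+|\nabla(b_\xi^2)|\lesssim\rho+|\nabla\bar R|\lesssim\mu.\tag{4.3}$$

For $r\le d\lesssim\ell$, write $f=O_d(g)$ if, pointwise in Lagrangian coordinates,
$$|\nabla^{n_1}\partial_t^{n_2}f|\lesssim g\,d^{-n_1}\varepsilon^{-2n_2}\qquad\text{for all }n_1,n_2\ge0.$$
A slow function with $|f|\lesssim\mu$ is $O_d(\mu)$, because $\varepsilon^{-n}\le\mu\varepsilon^{-2n}$ for $n\ge1$. In particular, $b_\xi^2$ and $\nabla(b_\xi^2)$ are $O_d(\mu)$.

### Step 2. The pipes

Fix $\xi$. Take orthonormal Lagrangian coordinates $(y,z)\in\mathbb R^2\times\mathbb R$ with $z$ along $\xi$, and put $\mathbf e=\partial_z\Phi=F\xi$.

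For $j\in\ell\mathbb Z^2$, let $\beta_j(z,t)=b_\xi(j,z,t)$, and discard those $j$ for which $\beta_j\equiv0$. To each remaining $j$ attach two pipes $i=(j,\pm)$, with centres $y_i=j\pm a_j$. The offsets satisfy $\ell/2\le|a_j|\le\ell$ and are chosen in Step 3.

Fix a nonzero even function $\Psi\in C_c^\infty(\{|Y|<1\})$ on $\mathbb R^2$. Let $g^{kl}=\nabla_xy_k\cdot\nabla_xy_l$ and
$$\psi_i(Y,z,t)=n_i(z,t)\,g^{kl}(y_i,z,t)\,\partial_k\partial_l\Psi(Y),$$
where $n_i>0$ is determined by $\int\psi_i^2\,dY=1/2$. Since $(g^{kl})$ is close to the identity, $n_i$ is a smooth bounded function of $g^{kl}(y_i,z,t)$. With $Y=(y-y_i)/r$, define
$$A_i=-\ell r\,\beta_jn_i\Psi(Y)\,\mathbf e,\qquad w_i=\operatorname{curl}\operatorname{curl}A_i,\qquad w_i^0=\frac\ell r\,\beta_j\psi_i\,\mathbf e.$$
The curls are taken in $x$. These fields are supported in $Q_5\cap\{|y-y_i|\le r\}$, and
$$A_i=O_r(\ell r),\qquad w_i=O_r(\ell/r).\tag{4.4}$$

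We have $w_i=\nabla\operatorname{div}A_i-\Delta A_i$ and $\operatorname{div}A_i=-\ell r\Psi\,\partial_z(\beta_jn_i)$. Also $g^{kl}(y,z,t)-g^{kl}(y_i,z,t)=O_r(r)$ on the pipe. Hence
$$w_i-w_i^0=\beta_j\,O_r(\ell)+\partial_z\beta_j\,O_r(\ell)+O_r(\ell r\varepsilon^{-2}).$$
By (4.3), $\beta_j^2$ and $\beta_j\partial_z\beta_j$ are $O_r(\mu)$ on the pipe. It follows that
$$w_i\otimes w_i-w_i^0\otimes w_i^0=O_r(\mu\ell^2/r+\ell^2\varepsilon^{-2})=O_r(\mu\ell^2/r).\tag{4.5}$$

### Step 3. Disjointness

We choose the offsets one at a time, running through all cells and directions, so that all pipes have disjoint supports.

The *material axis* of pipe $i$ is the curve that is transported by the true velocity and equals $\{y=y_i,\ |x|\le6\}$ at the central time of its cell. By (4.1), the flows of $v$ and $\bar v$ differ by $O(\varepsilon^K)=O(r)$. So each pipe stays within $O(r)$ of its material axis.

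By Lemma 3, the true flow is uniformly bi-Lipschitz on a cell and its neighbours. Suppose that pipe $i$ meets an earlier pipe. Then, at the central time of the cell of $i$, the earlier material axis passes within $O(r)$ of the segment $\{y=y_i,\ |x|\le6\}$.

At that time, cover the tube $\{|y-j|\le2\ell,\ |z|\le7\}$ by $O(1/\ell)$ balls of radius $\ell$. The earlier axes that matter belong to $O(1)$ families, one for each neighbouring cell and direction. The cell itself counts as a neighbour.

Transport one of the balls to the central time of such a family. Its image has diameter $O(\ell)$. It therefore meets $O(1)$ straight axes of that family, within segments of length $O(\ell)$. So the earlier axes inside each ball are covered by $O(\ell/r)$ balls of radius $O(r)$. Inside the whole tube they are covered by $O(1/r)$ such balls.

Projecting onto the $y$-plane shows that the forbidden offsets $a_j$ have area $O(r)$. Since $r=\varepsilon^{10}\ell^2$, an admissible offset exists when $M$ is large. The two pipes of one pair are disjoint because $|a_j|\ge\ell/2$.

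Let $w$ be the sum of all the fields $\delta_P^{1/2}w_i$, in the original variables.

### Step 4. The new stress

Fix $\tilde\zeta\in C_c^\infty(Q_7;[0,1])$ equal to $1$ on $Q_6$. For each pair of pipes put
$$d_j=r+\min_\pm|y-y_{(j,\pm)}|+\ell(1-\tilde\zeta).$$
We use (2.3), (4.2) and disjointness. Apart from (4.5), there are three errors to include in $R'$.

*Transport.* In Lagrangian coordinates $D_{\bar v}=\partial_t$. By Lemma 4(a) and (4.4), $M\mathcal L_{\bar v}w_i$ is the divergence of a symmetric tensor supported in the pipe, of size
$$O_r(M\varepsilon^{-2}\ell)=O_r(\varepsilon\ell^2/r).\tag{4.6}$$

*Mollification.* We include directly the tensors
$$R_P-\bar R\qquad\text{and}\qquad M\big((v-\bar v)\otimes w_i+w_i\otimes(v-\bar v)\big).\tag{4.7}$$

*Oscillation.* Take an even $\vartheta\in C_c^\infty(\mathbb R^2)$ whose integer translates sum to $1$, so that $\int\vartheta=1$. Write $f_\varrho=\varrho^{-2}f(\cdot/\varrho)$. For each direction,
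$$\sum_iw_i^0\otimes w_i^0-b_\xi^2\,\mathbf e\otimes\mathbf e=\sum_j\Big[(\beta_j^2-b_\xi^2)\,\vartheta\Big(\frac{y-j}\ell\Big)+\ell^2\beta_j^2G_j\Big]\mathbf e\otimes\mathbf e,$$
where
$$G_j=\sum_{i=(j,\pm)}(\psi_i^2)_r(y-y_i)-\vartheta_\ell(y-j).$$
By (4.3) and the fundamental theorem of calculus, the first term in the bracket is $O_\ell(\mu\ell)$. We include it directly.

For the second term, choose $m$ with $\ell\le2^mr<2\ell$. Then $G_j$ is the sum of the following pieces:

- $(\psi_i^2-\frac12\vartheta)_r(y-y_i)$, for $i=(j,\pm)$;
- $\frac12(\vartheta_\varrho-\vartheta_{2\varrho})(y-y_i)$, for $i=(j,\pm)$ and $\varrho=r,2r,\dots,2^{m-1}r$;
- $\frac12\sum_i\vartheta_{2^mr}(y-y_i)-\vartheta_\ell(y-j)$.

Each piece has integral zero and is even about its centre, so its moments of orders $0$ and $1$ vanish. Rescale a piece of scale $\varrho$ to unit size and apply $\mathcal B$ twice. This writes the piece as a double divergence in $y$ of a tensor supported within $O(\varrho)$ of its centre, whose $n$-th derivatives in $y$ are $O(\varrho^{-n})$.

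Only the first kind of piece depends on $(z,t)$, and it does so smoothly through $g^{kl}(y_i,z,t)$. At a given point of $Q_6$, only the scales $\varrho\gtrsim d_j$ contribute. Summing over them gives $G_j=\partial_{y_k}\partial_{y_l}\Theta^{kl}$, where $\Theta$ is supported in $\{|y-j|\lesssim\ell\}$ and
$$\nabla_y\Theta,\ \partial_z\nabla_y\Theta=O_{d_j}(1/d_j),\qquad \Theta,\ \partial_z\Theta,\ \partial_z^2\Theta=O_{d_j}(\ell/d_j).$$

Apply Lemma 4(b) to $\ell^2\beta_j^2\Theta$ and use (4.3). Together with the first term in the bracket, this gives a stress supported in $Q_5\cap\{|y-j|\lesssim\ell\}$, of size
$$O_{d_j}\big(\mu\ell^2/d_j+\varepsilon^{-1}\ell^3/d_j\big)=O_{d_j}(\mu\ell^2/d_j).\tag{4.8}$$

Let $R'$ be the sum of the tensors (4.5)–(4.8), each multiplied by its $\delta_P$. Then (2.1) holds. Only $O(1)$ of these tensors contribute at any point.

### Step 5. The new gauge

Let $d=\min(\ell,\min_jd_j)$. The inner minimum is over all pairs in all cells, and $d_j$ is ignored outside its $Q_7$. Since $d_j>\ell$ near $\partial Q_7$, the function $d$ is Lipschitz. We have $r\le d\le\ell$ everywhere, and $d\le2r$ on $\operatorname{supp}w$. Because $D_{\bar v}y=0$, (4.1) gives, in the original variables,
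$$|\nabla d|\lesssim\lambda,\qquad|D_ud|\lesssim S\ell.\tag{4.9}$$

Define
$$\lambda'=\frac\lambda d,\qquad\delta'=\frac{\delta\mu\ell^2}{d},\qquad S'=\varepsilon M\lambda'\delta'^{1/2}\ge S\varepsilon^{3/2}\ell d^{-3/2}.$$
Using $d\le\varepsilon^8$ and $\varepsilon^{3/2}r^{1/2}\ge M^{-1}$, we obtain
$$S'\ge\varepsilon^{-2}S\,\frac\ell d\quad\text{everywhere},\qquad S'\gtrsim\lambda\delta^{1/2}\frac{\ell}{r^2}\quad\text{on }\operatorname{supp}w.\tag{4.10}$$

In a cell, the tensors (4.5), (4.6) and (4.8) satisfy
$$[\,\cdot\,]_{\bar v,\,1/d,\,\varepsilon^{-2}}\lesssim\mu\ell^2/d.$$
The same holds for (4.7). Indeed, by (4.1) this quantity is $O(\varepsilon^K)$ for $v-\bar v$ and for $R_P-\bar R$, and $M\varepsilon^K\le\varepsilon\ell$.

Since $\varepsilon^K\le d$, (2.2) allows us to replace $\bar v$ by $v$. We treat (4.4) in the same way. Returning to the original variables and using (4.10), we find
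$$[R']_{u,\lambda',S'}\lesssim\delta',\qquad[\nabla(u+w)]_{u,\lambda',S'}\lesssim S',\qquad[w]_{u,\lambda',S'}\lesssim S'/\lambda'.$$
By (2.2) again, the subscript $u$ may be replaced by $u+w$. This is (G2) up to an absolute constant.

For $g=\lambda'$ or $g=\delta'$, (4.9) and (4.10) give
$$|\nabla\log g|\lesssim\lambda(\varepsilon^{-1}+d^{-1})\lesssim\lambda',\qquad |D_{u+w}\log g|\lesssim S(\varepsilon^{-1}+\ell/d)+|w|\lambda'\lesssim S'.$$
So, after multiplication by an absolute constant, $(\lambda',\delta')$ is a gauge with parameter $\varepsilon M=M^{14/15}$. The conditions (3.1) hold with $\Gamma=M^3$, since $\ell/r^2=\varepsilon M^3$.

Finally,
$$\lambda'\delta'\lesssim\lambda\delta\mu\Big(1+\sum_j\ell^2d_j^{-2}\mathbf 1_{\{d_j<\ell\}}\Big).$$
On a disc $\{|y-y_i|<\ell\}$ with $z$ and $t$ fixed, the values of $\lambda\delta\mu$ are comparable. The average of $\ell^2(r+|y-y_i|)^{-2}$ over that disc is $O(\log(\ell/r))$. The tubes formed by these discs have bounded overlap. Integrating in $z$ and summing gives
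$$\int\lambda'\delta'\lesssim\log M\int\lambda\delta\mu,$$
which is the required estimate. ∎

## 5. Proof of Proposition B

We first need a disc packing whose radii are polynomial in the uncovered area.

**Lemma 6.** *There is an absolute $m\ge1$ such that, for every small $\eta$, the square $[-5,5]^2$ contains finitely many disjoint open discs with radii in $[\eta^m,\eta]$ that cover all but area $O(\eta)$.*

*Proof.* First work in the unit square, with a large integer $k$. At stage $n\ge1$, inscribe a disc in every grid square of side $k^{-n}$ whose interior misses all earlier discs. Let $A_n$ be the uncovered area and $k^nP_n$ the total perimeter, so that $A_0=1$ and $P_0=0$.

The squares of stage $n+1$ that meet an earlier circle have total area at most $CP_n/k$. At most $A_nk^{2n+2}$ new discs are added. Hence
$$A_{n+1}\le(1-\pi/4)A_n+CP_n/k,\qquad P_{n+1}\le\pi A_n+P_n/k.$$
For a large fixed $k$, this gives $A_n+P_n/16\le2^{-n}$. Stop when $2^{-n}\le\eta$. Then tile $[-5,5]^2$ by copies of this configuration with side between $\eta/2$ and $\eta$. ∎

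The next lemma is the source of the gain over $1/2$.

**Lemma 7.** *There is an absolute $N_1$ with the following property. Let $\Lambda\ge2$ and let $\xi$ be a unit vector. Let $v$ be smooth and divergence-free on $Q_{10}$, and let $a\in C_c^\infty(Q_4)$. Assume $\|v\|_{C^K}\le\Lambda$ and $\|a\|_{C^{K+1}}\le\Lambda$. Then there are $w,q,\Sigma\in C_c^\infty(Q_9)$, with $\operatorname{div}w=0$ and $\Sigma$ symmetric, such that*
$$\mathcal L_vw+\operatorname{div}(w\otimes w+a^2\xi\otimes\xi)+\nabla q=\operatorname{div}\Sigma,$$
$$\|w\|_{C^{K+1}}+\|\Sigma\|_{C^K}\le\Lambda^{N_1},\qquad\sup_t\|\Sigma\|_{W^{1,1}}\le\Lambda^{-1}.$$

*Proof.* Let $\eta=\Lambda^{-n_0}$, where the absolute constant $n_0\ge6$ is chosen last. Put $\theta=\eta^{m+3}$ and $r=\theta^4$. Use orthonormal coordinates $(y,z)$ with $z$ along $\xi$. Let $y_j$ and $\varrho_j$ be the centres and radii from Lemma 6.

**Straight sheets.** Take $\chi\in C_c^\infty(-1,1)$ such that the functions $\chi_n(t)=\chi(t/\theta-n)$ satisfy $\sum_n\chi_n^2=1$. Take $\psi\in C_c^\infty(-1,1)$ with $\int\psi^2=1$. Put $\varrho_{jn}=(1-\eta)\varrho_j$ for even $n$, and $\varrho_{jn}=(1-2\eta)\varrho_j$ for odd $n$.

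In the $j$-th summand below, $(\varrho,\phi)$ are polar coordinates about $y_j$. Define
$$W_n=\chi_n(t)\sum_ja(y_j,z,t)\Big(\frac\varrho r\Big)^{1/2}\psi\Big(\frac{\varrho-\varrho_{jn}}r\Big)e_\phi,$$
$$p_n=\chi_n(t)^2\sum_ja(y_j,z,t)^2\int_{(\varrho-\varrho_{jn})/r}^\infty\psi^2.$$
Each summand $W$ of $W_n$ is a pure swirl. It is therefore divergence-free and satisfies $W\cdot\nabla W=-|W|^2e_\varrho/\varrho$. This gives the exact identity
$$W_n\cdot\nabla W_n=\nabla p_n-(\partial_zp_n)\,\xi.\tag{5.1}$$

The integral in the definition of $p_n$ equals $1$ for $\varrho\le(1-3\eta)\varrho_j$. The discs have radius at most $\eta$ and miss only area $O(\eta)$. Hence
$$\Big\|\sum_n\partial_zp_n-\partial_z(a^2)\Big\|_{L^1}\lesssim\Lambda^2\eta.\tag{5.2}$$

We have $\sum\varrho_j^2\lesssim1$ and $\sum\varrho_j\lesssim\eta^{-m}$. In particular, the support of $W_n$ has volume $O(r\eta^{-m})$. Therefore
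$$\|W_n\|_{L^2}^2+\|\nabla p_n\|_{L^1}+\|\nabla\partial_zp_n\|_{L^1}\lesssim\Lambda^2\eta^{-m},\qquad \|W_n\|_{L^1}+\theta\|\partial_tW_n\|_{L^1}\lesssim\Lambda(r\eta^{-m})^{1/2}.\tag{5.3}$$

**Transport.** Let $\bar v$ be the space-time mollification of $v$ at scale $r^2$, with a nonnegative kernel. Let $\Phi_n$ be its flow from time $n\theta$, and let $F_n=\nabla\Phi_n$. For $|t-n\theta|\le\theta$,
$$|\Phi_n-\mathrm{id}|+|F_n-I|+|\nabla^2\Phi_n|\lesssim\Lambda\theta.\tag{5.4}$$

Put $w_n=(F_nW_n)\circ\Phi_n^{-1}$ and $q_n=-p_n\circ\Phi_n^{-1}$. Each $w_n$ is divergence-free and supported in $Q_5$. At most two consecutive indices are active at any time. Their straight sheets are at distance $\gtrsim\eta^{m+1}$ and are displaced by $O(\eta^{m+2})$. So the $w_n$ have disjoint supports.

The chain rule and (5.1) give
$$(\mathcal L_{\bar v}w_n)\circ\Phi_n=F_n\partial_tW_n+2(\nabla\bar v\circ\Phi_n)F_nW_n,$$
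$$(w_n\cdot\nabla w_n+\nabla q_n)\circ\Phi_n=(F_n-F_n^{-T})\nabla p_n+\nabla^2\Phi_n(W_n,W_n)-(\partial_zp_n)F_n\xi.$$
Integration along the volume-preserving flow gives $\|g\circ\Phi_n^{-1}-g\|_{L^1}\lesssim\Lambda\theta\|\nabla g\|_{L^1}$. We apply this to $g=\partial_zp_n$. Together with (5.3) and (5.4), it yields
$$\|\mathcal L_{\bar v}w_n+w_n\cdot\nabla w_n+\nabla q_n+(\partial_zp_n)\xi\|_{L^1}\lesssim\Lambda^2\theta^{-1}(r\eta^{-m})^{1/2}+\Lambda^3\theta\eta^{-m}\lesssim\Lambda^3\eta.$$

Let $\tilde w=\sum w_n$ and $q=\sum q_n$. Since $\operatorname{div}(a^2\xi\otimes\xi)=\partial_z(a^2)\xi$, (5.2) shows that
$$\tilde f=\mathcal L_{\bar v}\tilde w+\operatorname{div}(\tilde w\otimes\tilde w+a^2\xi\otimes\xi)+\nabla q\quad\text{satisfies}\quad\|\tilde f\|_{L^1}\lesssim\Lambda^3\eta.$$

**Angular momentum.** Let $J(t)=\int x\times\tilde w$. Then $|J|\lesssim\Lambda\eta$ by (5.3), and $|J'|=|\int x\times\tilde f|\lesssim\Lambda^3\eta$.

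Fix smooth divergence-free fields $U_k$ supported in $\{6<|x|<7\}$ with $\int x\times U_k=e_k$, for $k=1,2,3$. Put $w=\tilde w-\sum J_kU_k$, and define $f$ like $\tilde f$ with $w$ in place of $\tilde w$.

The correction is supported away from $\tilde w$, so $\|f\|_{L^1}\lesssim\Lambda^3\eta\le\eta^{1/2}$. The field $w$ has zero momentum and zero angular momentum at all times. Hence $\int f=0$ and $\int x\times f=0$.

**The stress.** Use Lemma 4(c) on $\{|x|<8\}$ to define
$$\Sigma=\mathcal Rf+(v-\bar v)\otimes w+w\otimes(v-\bar v).$$
The required equation then holds.

All the scales used are fixed powers of $\eta$. Moreover $\Lambda\le\eta^{-1}$ and $\theta\|\nabla\bar v\|_{C^0}\le1$. Differentiating the formulas therefore gives
$$\|w\|_{C^{K+1}}+\|f\|_{C^K}+\|\Sigma\|_{C^K}\le\eta^{-N_2},$$
with $N_2$ independent of $n_0$. For $\mathcal Rf$ we used Lemma 4(c) with $p=4$, the Sobolev embedding, and the fact that $\mathcal R$ commutes with $\partial_t$.

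By interpolation between $L^1$ and $L^\infty$, there is $p>1$, depending only on $N_2$, with $\|f\|_{L^p}\lesssim\eta^{1/4}$. Thus $\|\mathcal Rf\|_{W^{1,1}}\lesssim\eta^{1/4}$.

Finally, $\|v-\bar v\|_{C^1}\lesssim\Lambda r^2$ and $\|w\|_{W^{1,1}}\lesssim\Lambda/r$. So $\|\Sigma\|_{W^{1,1}}\lesssim\eta^{1/4}$, and taking $n_0$ large makes this at most $\Lambda^{-1}$. ∎

**Proof of Proposition B.** In each cell, now measure perturbations in units of $M\delta_P^{1/2}$ and stresses in units of $M^2\delta_P$. The factor $M$ disappears from (2.3), and the stress to be cancelled is $M^{-2}R_P$.

Let $\bar R$ be the mollification of $M^{-2}R_P$ at scale $M^{-2}$. Then
$$|\bar R|\lesssim M^{-2},\qquad\|\bar R\|_{C^{K+1}}\lesssim1,\qquad\|M^{-2}R_P-\bar R\|_{C^1}\lesssim M^{-4}.$$
With $\zeta$ as in Section 4, put $a_\xi=\zeta\,\gamma_\xi(I+\bar R)^{1/2}$. Then $\|a_\xi\|_{C^{K+1}}\lesssim1$ and $\sum_\xi a_\xi^2\,\xi\otimes\xi=\bar R+\zeta^2I$.

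Colour the cells with $O(1)$ colours so that cells of the same colour are disjoint. We perform one round for each colour and each $\xi\in\Xi$. In round $n$, apply Lemma 7 to $a_\xi$ in every cell of that colour. The field $v$ is the current velocity, which includes all perturbations from earlier rounds. The parameter is $\Lambda_n$, where
$$\Lambda_1=M^4,\qquad\Lambda_{n+1}=\Lambda_n^{N_1+1}.$$
By Lemma 3, the hypotheses of Lemma 7 hold in every round if $M$ is large.

Let $w$ be the sum of all the perturbations. Let $R'$ be the sum of all the tensors $\Sigma$ and $M^{-2}R_P-\bar R$, in the original units. Adding the equations of all rounds gives (2.1).

Each summand of $R'$ has $W^{1,1}$ norm $O(M^{-4})$ in its cell. Undoing the scaling and using bounded overlap gives, at every time,
$$\int(\lambda|R'|+|\nabla R'|)\lesssim M^{-2}\int\lambda\delta.$$

There are $O(1)$ rounds. So in each cell the new velocity, its gradient and $R'$ are bounded in $C^K$ by an absolute power of $M$. The same is then true of all the words in (G2). Outside the cells, the velocity is unchanged and $R'=0$. Hence (G1), (G2) and (3.1) hold for $(2\lambda,M^N\delta)$, with parameter and size $M^N$, if $N$ is a large absolute constant. ∎

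## 6. Proofs of Theorems 1 and 2

### Proof of Theorem 2

By classical local existence, there are smooth Euler solutions near $t=0$ and near $t=T$ that take the values $u_0$ and $u_1$ at those times. Join them by a smooth divergence-free field $v$ with constant mean on $[0,T]$.

The Leray projection $f$ of $\partial_tv+\operatorname{div}(v\otimes v)$ has mean zero and vanishes near $t=0$ and $t=T$. The tensor $R=\nabla\Delta^{-1}f+(\nabla\Delta^{-1}f)^T$ satisfies $\operatorname{div}R=f$. Extend $R$ by zero, and extend $v$ to a smooth compactly supported divergence-free field.

All sufficiently large constants $(\lambda_0,\delta_0)$ form an $M$-gauge for $(v,R)$. Theorem 5 gives a weak solution on $[0,T]$ in $C_tH^{s_0}$. If $\lambda_0$ is large, it equals $v$ near both endpoints. ∎

### A compactly supported solution with helicity

**Lemma 8.** *There is a weak solution $U\in C(\mathbb R;H^{s_0}(\mathbb R^3))$, compactly supported in $Q_1$, with $\int\mathcal H(U(t))\,dt>0$.*

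*Proof.* The field
$$\mathbf B=(\sin x_3+\cos x_2,\ \sin x_1+\cos x_3,\ \sin x_2+\cos x_1)$$
satisfies $\operatorname{curl}\mathbf B=\mathbf B$, and $\mathbf B\otimes\mathbf B$ has mean $I$. So $Y=\mathbf B\otimes\mathbf B+\frac12(1-|\mathbf B|^2)I$ is a symmetric, divergence-free trigonometric polynomial with mean zero.

For symmetric $\Theta$, the tensor $(\operatorname{inc}\Theta)_{ij}=\epsilon_{ikl}\epsilon_{jmn}\partial_k\partial_m\Theta_{ln}$ is symmetric and divergence-free. A computation on each Fourier mode shows that $Y=\operatorname{inc}\Theta$ for $\Theta=\Delta^{-2}\operatorname{inc}Y$.

Fix a nonzero $\chi\in C_c^\infty(Q_{1/2})$. For large $\nu$, put
$$v=\nu^{-2}\operatorname{curl}\operatorname{curl}\big(\chi\,\mathbf B(\nu x)\big).$$
Write $O(\nu^{-1})$ for fields supported in $\operatorname{supp}\chi$ whose $C^n$ norms are at most $C_n\nu^{n-1}$. Then
$$v=\chi\mathbf B(\nu x)+O(\nu^{-1}),\qquad\chi^2Y(\nu x)=\nu^{-2}\operatorname{inc}\big(\chi^2\Theta(\nu x)\big)+O(\nu^{-1}),$$
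and $\partial_tv=\operatorname{div}\mathcal S\big(\nu^{-2}\partial_t\chi\,\mathbf B(\nu x)\big)$. Hence $\partial_tv+\operatorname{div}(v\otimes v-R)$ is a gradient for some symmetric $R=O(\nu^{-1})$.

For a large $C$ independent of $\nu$, the constants $\lambda_0=C\nu^{3/2}$ and $\delta_0=C\nu^{-1}$ form an $M$-gauge for $(v,R)$, with $S_0\ge C\nu$. For large $\nu$, Theorem 5 gives a weak solution $U$ on $\mathbb T^3$, compactly supported in $Q_1$, with $\|U-v\|_{H^{1/2}}\lesssim\nu^{1/4}$. Since $\|v\|_{H^{1/2}}\lesssim\nu^{1/2}$,
$$\mathcal H(U)=\mathcal H(v)+O(\nu^{3/4})=3\nu\int\chi^2\,dx+O(\nu^{3/4}).$$
The time integral is positive for large $\nu$.

The field $U$ is also a weak solution on $\mathbb R^3$. Indeed, on the unit ball any divergence-free test field is a curl, and we can cut off its potential outside that ball. ∎

### Two lemmas on functions of time

**Lemma 9.** *Let $u$ be a weak solution that is bounded and continuous in $H^s(\mathbb R^3)$, with $s>1/2$. Then $\mathcal E(u)$ is Hölder continuous with exponent $\frac{2s}{2s+1}>\frac12$, and $\mathcal H(u)$ is Hölder continuous with exponent $\frac{2s-1}{2s+1}$.*

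*Proof.* Let $u_\kappa$ be a smooth Fourier truncation of $u$ at frequency $\kappa\ge1$. Then
$$|\mathcal E(u)-\mathcal E(u_\kappa)|\lesssim\kappa^{-2s},\qquad|\mathcal H(u)-\mathcal H(u_\kappa)|\lesssim\kappa^{1-2s}.$$
The equation and the embedding $H^{1/2}\subset L^3$ give $|\frac d{dt}\mathcal E(u_\kappa)|\lesssim\kappa$ and $|\frac d{dt}\mathcal H(u_\kappa)|\lesssim\kappa^2$. For $|t-t'|\le1$, take $\kappa=|t-t'|^{-1/(2s+1)}$. ∎

**Lemma 10.** *Let $0<\beta<\alpha<1$. Let $g\in C^\alpha(\mathbb R)$ be supported in $[-1,1]$, with $\int g>0$.*

*(a) Let $f\in C^\alpha(\mathbb R)$ be bounded, with $\inf f>0$. There are $n\in\mathbb N$, $\theta\in(0,1)$ and $C$ such that, for every small $\tau_0$ and with $\tau_k=\theta^k\tau_0$,*
$$f(t)=\sum_{k\ge0}\sum_{j\in\mathbb Z}c_{kj}\,g\Big(\frac t{\tau_k}-\frac jn\Big),\qquad0\le c_{kj}\le C\theta^{k\beta}.\tag{6.1}$$

*(b) Every bounded uniformly continuous $f$ has an expansion of the same form with real coefficients $|c_{kj}|\le C2^{-k}$ and scales $0<\tau_k\le2^{-k}\tau_0$. Here $\tau_0$ can be arbitrarily small, and $n$ and $C$ do not depend on it.*

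*Proof.* Normalize $\int g=1$ and put
$$A_\tau f(t)=\frac1n\sum_jf(j\tau/n)\,g(t/\tau-j/n).$$
Fix $\gamma\in(\beta,\alpha)$ and write $|\cdot|_\gamma$ for the Hölder seminorm. Comparison of a Riemann sum with its integral gives $\|A_\tau1-1\|_\infty\lesssim n^{-\alpha}$. Also $|A_\tau1|_\alpha\lesssim\tau^{-\alpha}$, so interpolation gives $|A_\tau1|_\gamma\lesssim n^{\gamma-\alpha}\tau^{-\gamma}$.

On an interval of length $\tau$, write $f$ as its value at one point plus a remainder. This gives
$$\tau^{-\gamma}\|f-A_\tau f\|_\infty+|f-A_\tau f|_\gamma\le C_g\big(|f|_\gamma+n^{\gamma-\alpha}\tau^{-\gamma}\|f\|_\infty\big),\tag{6.2}$$
with $C_g$ independent of $n$ and $\tau$.

(a) Choose $\theta$ with $\theta^\beta\le1/2$ and $2C_g\theta^{\gamma-\beta}\le1$. Put $m_k=\theta^{k\beta}\inf f$ and $L_f=\max(3,\sup f/\inf f)$. Choose $n$ with $2C_gL_fn^{\gamma-\alpha}\le\theta^\beta$. We construct functions $f_k$ with
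$$m_k\le f_k\le L_fm_k,\qquad2C_g|f_k|_\gamma\le m_{k+1}\tau_k^{-\gamma}.$$
For small $\tau_0$, these bounds hold for $f_0=f$.

Given $f_k$, let $F=f_k-2m_{k+1}\ge0$ and $f_{k+1}=f_k-A_{\tau_k}F$. By (6.2),
$$\|f_{k+1}-2m_{k+1}\|_\infty\le m_{k+1},\qquad|f_{k+1}|_\gamma\le m_{k+1}\tau_k^{-\gamma}=\theta^{\gamma-\beta}m_{k+2}\tau_{k+1}^{-\gamma}.$$
This closes the induction. Since $f_k\to0$, summing the differences $f_k-f_{k+1}$ gives (6.1).

(b) For bounded uniformly continuous $f$, we have $\limsup_{\tau\to0}\|f-A_\tau f\|_\infty\lesssim n^{-\alpha}\|f\|_\infty$. Fix $n$ large. Put $f_0=f$ and $f_{k+1}=f_k-A_{\tau_k}f_k$, with $\tau_k$ so small that $\|f_{k+1}\|_\infty\le\frac12\|f_k\|_\infty$. ∎

### Proof of Theorem 1

It suffices to work in a small ball of $\mathbb R^3$. Extend the prescribed functions to $\mathbb R$ by their endpoint values.

A sum of solutions with separated supports is a solution, and their energies and helicities add. Let $U$ be as in Lemma 8. Its mirror image $U^*(x,t)=-U(-x,t)$ is a solution with the same energy and the opposite helicity.

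The rescaled copy
$$\frac\varrho{\tau_k}\,U\Big(\frac{x-x_0}\varrho,\ \frac t{\tau_k}-\frac jn\Big),\qquad0<\varrho\le1,\tag{6.3}$$
is also a solution. Its helicity carries the factor $\varrho^4\tau_k^{-2}$, and its energy carries the factor $\varrho^5\tau_k^{-2}$. For $0\le s\le s_0$, its squared $H^s$ norm is $O(\varrho^{5-2s}\tau_k^{-2})$.

For fixed $k$, copies whose indices $j$ are congruent modulo $2n$ have disjoint time supports. They can share a ball, so $2n$ balls suffice for level $k$. In each construction below the radii are $O(\tau_k^{2/5})$. Hence, for small $\tau_0$, the balls of all levels fit, with disjoint closures, inside any prescribed ball. We omit copies whose coefficient is zero.

**(a) The helicity.** Write $h=h_+-h_-$, where $h_\pm\ge1$ are bounded and Lipschitz. By Lemmas 8 and 9, Lemma 10(a) applies to $h_\pm$ with $g=\mathcal H(U)$.

Realize each term of (6.1) by a copy (6.3) with $\varrho=(c_{kj}\tau_k^2)^{1/4}$, using $U$ for $h_+$ and $U^*$ for $h_-$. The squared $H^s$ norm of this copy is
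$$O\big(c_{kj}^{(5-2s)/4}\,\tau_k^{(1-2s)/2}\big).$$
Since $c_{kj}\le C\theta^{k\beta}$, this decays geometrically in $k$ for some $s=s_1>1/2$.

The sum $u^{(1)}$ of the copies is therefore a weak solution, bounded and continuous in $H^{s_1}$, with helicity $h$. Each copy has energy $O(\tau_k^{1/2})$. So $\mathcal E(u^{(1)})\le\frac12\min e$ if $\tau_0$ is small.

**The energy.** Let $V$ be a sum of spatial translates of $U$ and $U^*$ with disjoint supports. It has zero helicity at all times, and $\int\mathcal E(V)\,dt>0$.

By Lemma 9, both $f=e-\mathcal E(u^{(1)})$ and $g=\mathcal E(V)$ are Hölder continuous with an exponent above $1/2$. Apply Lemma 10(a) to them with some $\beta>1/2$.

Realize each term by a copy of $V$ with $\varrho=(c_{kj}\tau_k^2)^{1/5}$, placed in a part of $B$ away from $u^{(1)}$. Its squared $H^s$ norm is
$$O\big(c_{kj}^{(5-2s)/5}\,\tau_k^{-4s/5}\big).$$
This decays geometrically when $\beta(5-2s)>4s$. Since $\beta>1/2$, that inequality holds for some $s\in(1/2,s_1]$.

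The sum $u^{(2)}$ of these copies has energy $f$ and zero helicity. Thus $u=u^{(1)}+u^{(2)}$ has energy $e$ and helicity $h$. All the exponents depend only on $s_0$.

**(b)** Apply Lemma 10(b) to $h$, with $g=\mathcal H(U)$. Use copies of $U$ or $U^*$ according to the sign of $c_{kj}$, with $\varrho=(|c_{kj}|\tau_k^2)^{1/4}$. Their squared $H^{1/2}$ norms are $O(2^{-k})$. So the sum converges in $C_tH^{1/2}$ to a weak solution with helicity $h$. ∎
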